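\documentclass[11pt]{article}
\usepackage{mathrsfs}
\usepackage{amsmath,amssymb}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\CC{\mathcal{C}}
\def\R{\mathscr{R}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{\hspace*{\parindent}Theorem}
\newtheorem{lemma}{\hspace*{\parindent}Lemma}
\newtheorem{corollary}{\hspace*{\parindent}Corollary}
\title{Goodman's conjecture for polynomials\\ of univalent functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Goodman conjectured in 1948 a sharp bound for every Taylor coefficient of a
$p$-valent function in the unit disk in terms of the first $p$ coefficients.
We prove this bound, for all $p$ and all coefficients, for conformal mappings
of the disk into the Riemann surface of an arbitrary complex polynomial of
degree at most $p$, and we find all cases of equality. This settles the problem
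considered by Lyzzaik and Styer in 1978. Among the consequences are Goodman's
conjecture for all multivalent starlike and close-to-convex functions, sharp
distortion theorems, and lower bounds for the largest critical value of a
polynomial.
\end{abstract}

\section{Introduction}

Many estimates for a complex polynomial $P$ come from extremal problems posed
on the Riemann surface $\R(P)$ of its inverse function (see the survey
\cite{DubininUMN}). Dubinin \cite{Dubinin} obtained his four-point distortion
theorem in this way from Teichm\"uller's problem for rings on $\R(P)$, and he
asked for its counterpart for multivalent functions in the disk. The present
paper is concerned with simply connected domains on $\R(P)$ and with the
central extremal problem for multivalent functions, the coefficient problem.

Recall that a function $f(z)=b_0+b_1z+b_2z^2+\cdots$ holomorphic in the disk
$\D=\{|z|<1\}$ is $p$-valent if it takes no value more than $p$ times. Goodman
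\cite{Goodman48} (see also \cite{Goodman68}) conjectured that every such
function satisfies
\begin{equation}\label{eq:main}
|b_n|\le\sum_{k=1}^{p}D(p,k,n)\,|b_k|,\qquad n>p,
\end{equation}
where
$$
D(p,k,n)=\frac{2k\,(n+p)!}{(p+k)!\,(p-k)!\,(n-p-1)!\,(n^2-k^2)}.
$$
For $p=1$ this is the Bieberbach conjecture, proved by de Branges
\cite{deBranges}. For larger $p$, Goodman and Robertson \cite{GR} proved
(\ref{eq:main}) for typically real functions of order $p$. For $p$-valently
close-to-convex functions it was obtained by Livingston
\cite{Liv65,Liv69} when $n=p+1$ or $b_1=\cdots=b_{p-2}=0$, and by Leach
\cite{Leach} when the coefficients are real.

Let $S$ be the class of univalent functions $\varphi(z)=z+a_2z^2+\cdots$ in
$\D$. Denote by $\M_p$ the class of nonconstant functions $f=P\circ\varphi$,
where $\varphi\in S$ and $P$ is a polynomial of degree at most $p$. These are
the holomorphic functions that map $\D$ conformally onto a domain lying on one
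of the surfaces $\R(P)$, $\deg P\le p$, and they are $p$-valent. Lyzzaik and
Styer \cite{LS} showed that Goodman's conjecture for $\M_p$ is equivalent to a
family of conjectural coefficient inequalities in $S$. Todorov \cite{Todorov}
treated the case $f=\varphi^p$, and Grinshpan \cite{Grinshpan} reduced the
general case to a conjecture on functions of several variables. As far as we
know, the problem has remained open for every $p\ge2$. In Section~2 we prove
(\ref{eq:main}) in the whole class $\M_p$. We do not settle the conjecture for
arbitrary $p$-valent functions (see Remark~2).

Let us describe the extremal functions. We write $\{h\}_n$ for the coefficient
of $z^n$ in a power series $h$, and $K(z)=z/(1-z)^2$ for the Koebe function.
For $j,n\ge1$,
$$
\{K^j\}_n=\binom{n+j-1}{2j-1}=\frac{n}{(2j-1)!}\prod_{i=1}^{j-1}(n^2-i^2).
$$
Hence, if $f=P\circ K$ and $\deg P\le p$, then $b_n/n$ is a polynomial in $n^2$
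of degree less than $p$. Lagrange interpolation at the nodes $1^2,\ldots,p^2$
gives, for $n>p$,
\begin{equation}\label{eq:koebe}
b_n=\sum_{k=1}^p\frac nk\,b_k\prod_{\substack{1\le i\le p\\ i\ne k}}
\frac{n^2-i^2}{k^2-i^2}=\sum_{k=1}^p(-1)^{p-k}D(p,k,n)\,b_k .
\end{equation}
Thus (\ref{eq:main}) becomes an equality when $b_1,\ldots,b_p$ alternate in
sign, and their moduli can be prescribed at will by the choice of $P$.

The difficulty is that the constants $D(p,k,n)$ result from cancellation. For
$p=2$, for example, the coefficient of $b_1$ in $b_n$ is
$a_n-a_2\{\varphi^2\}_n$, and for the Koebe function its two terms have
opposite signs. Termwise use of the bounds $|a_j|\le j$ therefore does not give
(\ref{eq:main}). We subtract from $f$ an explicit expression built from
Bernstein polynomials and divide the remainder by $\varphi$. Along a L\"owner
chain the resulting functions satisfy a triangular system with no cancellation
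on its right-hand side, and they can be estimated by an extension of de
Branges' method (Lemma~\ref{lm:comp}). Applications are given in Section~3. In
particular, Corollary~\ref{cr:ctc} removes all the restrictions in the results
on close-to-convex functions quoted above, and Corollary~\ref{cr:crit} returns
to critical values of polynomials.

\section{The main result}

\begin{theorem}\label{th:main}
Let $p\ge1$ and $f(z)=\sum_{n\ge0}b_nz^n\in\M_p$. Then inequality
\emph{(\ref{eq:main})} holds for every $n>p$. Equality holds for a given $n>p$
if and only if $f(z)=P(K(\varepsilon z))$, where $\deg P\le p$,
$|\varepsilon|=1$, and the numbers $(-\overline\varepsilon)^kb_k$,
$k=1,\ldots,p$, lie on one closed ray issuing from the origin.
\end{theorem}

All power series in this section may be regarded as formal. Their limits, and
their derivatives and integrals with respect to a parameter, are taken
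coefficientwise. A prime means $\partial/\partial z$ and a dot means
$\partial/\partial t$. We write $h\ll h^*$ if $|\{h\}_m|\le\{h^*\}_m$ for all
$m$; this relation is preserved by sums and products. Put
$$
\omega_t(z)=K^{-1}\big(e^{-t}K(z)\big),\qquad t\ge0 .
$$
It follows from the definition that
\begin{equation}\label{eq:omega}
\omega_t\circ\omega_s=\omega_{t+s},\qquad
\dot\omega_t=-\omega_t\,\frac{1-\omega_t}{1+\omega_t},\qquad
\{\omega_t^m\}_n=O(e^{-mt})\quad(t\to\infty).
\end{equation}
The proof uses three classical results.

\begin{lemma}\label{lm:known}
\emph{a) (L\"owner \cite{Loewner}; see \cite[Chapter~3]{Duren}.)} For every
$\varphi$ in a dense subset of $S$ there are functions $\varphi_t\in S$,
$t\ge0$, with coefficients continuously differentiable in $t$, and a continuous
function $\kappa=\kappa(t)$, $|\kappa|=1$, such that $\varphi_0=\varphi$ and
\begin{equation}\label{eq:loewner}
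\frac{\partial}{\partial t}(e^t\varphi_t)
=\frac{1-\kappa z}{1+\kappa z}\,z\,(e^t\varphi_t)'.
\end{equation}

\emph{b) (de Branges \cite{deBranges}.)} If $\varphi\in S$, then
$\varphi\ll K$. If $|a_n|=n$ for some $n\ge2$, then
$\varphi(z)=\overline\varepsilon K(\varepsilon z)$ with $|\varepsilon|=1$.

\emph{c) (Askey and Gasper \cite{AG}, in the form given by Weinstein
\cite{Weinstein}; see also \cite{KS}.)} For $m\ge1$ and $s\ge0$ all Taylor
coefficients of the function
$$
K(z)\,\frac{1-\omega_s(z)}{1+\omega_s(z)}\,\omega_s(z)^m
=\frac{e^s\,\omega_s(z)^{m+1}}{1-\omega_s(z)^2}
$$
are nonnegative.
\end{lemma}

The sign of $\kappa$ is chosen so that $\varphi_t\equiv K$ satisfies
(\ref{eq:loewner}) with $\kappa\equiv1$.

We need a weaker kind of majorization than $\ll$. Let $\CC$ be the set of real
power series $H$, $H(0)=0$, such that for every $s\ge0$ all coefficients of
$K(z)H(\omega_s(z))$ are nonpositive. This set has the following properties:

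i) $\CC$ is a convex cone, closed under coefficientwise convergence;

ii) if $H\in\CC$ and $t\ge0$, then $H\circ\omega_t\in\CC$;

iii) if $E(0)=0$ and $E$ has nonpositive coefficients, then
$\frac{1-z}{1+z}E\in\CC$ and $E\in\CC$.

\noindent Property i) is clear and ii) follows from (\ref{eq:omega}). The first
inclusion in iii) is Lemma~\ref{lm:known}\,c), and the second is the first one
applied to $\frac{1+z}{1-z}E$.

Call a pair $(a,a^*)\in\C\times\mathbb{R}$ admissible if $a^*>0$ or $a=a^*=0$.
Put
$$
\nu(a,a^*)=\frac{|a|^2}{a^*}-a^*\quad(a^*>0),\qquad \nu(0,0)=0 .
$$
For $x\in\C$ consider the real-linear form
$\ell_x(a,a^*)=2\re(\overline xa)-(1+|x|^2)a^*$ on $\C\times\mathbb{R}$. Then
\begin{equation}\label{eq:ell}
\ell_x(a,a^*)=\nu(a,a^*)-\frac{|a-xa^*|^2}{a^*},\qquad a^*>0 .
\end{equation}
So $\nu=\max_x\ell_x$ on admissible pairs, and therefore $\nu$ is subadditive.
Also
$$
\nu(ca,|c|a^*)=|c|\,\nu(a,a^*)\quad(c\in\C),\qquad
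\nu(a,a^*)\ge2(|a|-a^*),
$$
and $\nu(a,a^*)\le0$ when $|a|\le a^*$. For series $h=\sum_{m\ge1}h_mz^m$ and
$h^*=\sum_{m\ge1}h_m^*z^m$ we write $h\lhd h^*$ if all pairs $(h_m,h_m^*)$ are
admissible and
$$
\N[h,h^*]:=\sum_{m\ge1}\nu(h_m,h_m^*)\,z^m\in\CC .
$$

\begin{lemma}\label{lm:prop}
\emph{a)} If $h\lhd h^*$ and $g\lhd g^*$, then
$c_1h+c_2g\lhd|c_1|h^*+|c_2|g^*$ for all $c_1,c_2\in\C$.

\emph{b)} If $h\lhd h^*$ and $\varphi\in S$, then $\varphi h\ll Kh^*$.
\end{lemma}

\textbf{Proof.} a) By subadditivity, $\N[c_1h+c_2g,|c_1|h^*+|c_2|g^*]$ is the
sum of $|c_1|\N[h,h^*]+|c_2|\N[g,g^*]$ and a series with nonpositive
coefficients. It belongs to $\CC$ by i) and iii).

b) By Lemma~\ref{lm:known}\,b) and the definition of $\CC$ with $s=0$,
$$
|\{\varphi h\}_n|\le\sum_{m<n}(n-m)|h_m|
\le\sum_{m<n}(n-m)\Big(h_m^*+\frac12\nu(h_m,h_m^*)\Big)\le\{Kh^*\}_n .
\quad\square
$$

Given a function $\kappa(t)$ with $|\kappa|=1$, introduce the operator
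$$
Lh=-\dot h+\frac{1-\kappa z}{1+\kappa z}\,zh'.
$$
It satisfies the Leibniz rule, and (\ref{eq:loewner}) means that
$L\varphi_t=\varphi_t$. The next lemma compares a solution of an inhomogeneous
equation for $L$ with a stationary solution corresponding to $\kappa\equiv1$.

\begin{lemma}\label{lm:comp}
Let $N\ge1$ be an integer and $0\le\lambda<N$. Let $h,r,q$ be power series in
$z$ depending on $t\ge0$, and let $h^*,r^*,q^*$ be real power series
independent of $t$, all six being $O(z^N)$. Suppose that each coefficient of
$h$ is a bounded continuously differentiable function of $t$, and that
\begin{equation}\label{eq:pair}
Lh=\lambda h+r+\frac{2q}{1+\kappa z},\qquad
\frac{1-z}{1+z}\,z(h^*)'=\lambda h^*+r^*+\frac{2q^*}{1+z}.
\end{equation}
If $\{q^*\}_N>0$, and if $q\ll q^*$ and $r\lhd r^*$ for all $t\ge0$, then
$h\lhd h^*$ for all $t\ge0$.
\end{lemma}

\textbf{Proof.} In this proof a subscript $m$ denotes the coefficient of $z^m$.
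Put
$$
A=\frac{zh'-q}{1+\kappa z},\qquad B=\kappa zA+q,
$$
and define $A^*,B^*$ in the same way from $h^*,q^*$ and $\kappa=1$. Then
$$
A+B=zh',\qquad A-B=\frac{1-\kappa z}{1+\kappa z}\,zh'-\frac{2q}{1+\kappa z}.
$$
Thus $A_{N-1}=A^*_{N-1}=0$, and for $m\ge N$ we have, using (\ref{eq:pair}),
\begin{align}
B_m&=\kappa A_{m-1}+q_m, & B_m^*&=A_{m-1}^*+q_m^*,\label{eq:r1}\\
mh_m&=A_m+B_m, & mh_m^*&=A_m^*+B_m^*,\label{eq:r2}\\
-\dot h_m&=\lambda h_m+r_m+B_m-A_m, &
0&=\lambda h_m^*+r_m^*+B_m^*-A_m^*.\label{eq:r3}
\end{align}
The starred equations give $(m-\lambda)h_m^*=2B_m^*+r_m^*$ and
$A_m^*=B_m^*+\lambda h_m^*+r_m^*$. Since $B_N^*=q_N^*>0$ and
$q_m^*,r_m^*\ge0$, induction on $m$ shows that
\begin{equation}\label{eq:pos}
h_m^*>0,\qquad A_m^*\ge B_m^*>0,\qquad m\ge N .
\end{equation}
We may therefore define
$$
H=\N[h,h^*],\quad J=\N[r,r^*],\quad
\alpha_m=\nu(A_m,A_m^*),\quad\beta_m=\nu(B_m,B_m^*).
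$$
By (\ref{eq:r1}), (\ref{eq:r2}), the subadditivity of $\nu$ and the inequality
$\nu(q_m,q_m^*)\le0$,
\begin{equation}\label{eq:two}
\beta_m\le\alpha_{m-1},\qquad mH_m\le\alpha_m+\beta_m,\qquad m\ge N,
\end{equation}
where $\alpha_{N-1}=0$.

Fix $m\ge N$ and $t$, and let $x=h_m/h_m^*$. Then $\ell_x(h_m,h_m^*)=H_m$,
$\ell_x(-\dot h_m,0)=-\dot H_m$ and $\ell_x(r_m,r_m^*)\le J_m$. By
(\ref{eq:r2}) the numbers $A_m-xA_m^*$ and $B_m-xB_m^*$ have sum zero; let
$\delta$ be their common modulus. Applying $\ell_x$ to the pair of equations
(\ref{eq:r3}) and using (\ref{eq:ell}), we obtain
$$
-\dot H_m\le\lambda H_m+J_m+\beta_m-\alpha_m
-\delta^2\Big(\frac1{B_m^*}-\frac1{A_m^*}\Big).
$$
In view of (\ref{eq:pos}), the series $X=-\dot H-\lambda H-J$ satisfies
\begin{equation}\label{eq:three}
X_m\le\beta_m-\alpha_m,\qquad m\ge N .
\end{equation}
Now put $E=zH'+\frac{1+z}{1-z}X$. This series is $O(z^N)$, and for $n\ge N$
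inequalities (\ref{eq:two}) and (\ref{eq:three}) give
$$
E_n=nH_n+X_n+2\sum_{m=N}^{n-1}X_m
\le2\beta_n+2\sum_{m=N}^{n-1}(\beta_m-\alpha_m)
=2\sum_{m=N}^{n}(\beta_m-\alpha_{m-1})\le0 .
$$
Since $J\in\CC$, properties i) and iii) show that for every $t$
$$
\Gamma(z,t):=-\dot H+\frac{1-z}{1+z}\,zH'-\lambda H
=J+\frac{1-z}{1+z}\,E\in\CC .
$$
The coefficients of $\Gamma$ are continuous in $t$. Fix $t_0\ge0$. By
(\ref{eq:omega}),
$$
\frac{d}{dt}\Big[e^{\lambda t}H(\omega_t(z),t_0+t)\Big]
=-e^{\lambda t}\,\Gamma(\omega_t(z),t_0+t).
$$
Each coefficient of the series in square brackets is $O(e^{(\lambda-N)t})$,
because $H=O(z^N)$ and each $H_m$ is bounded. Consequently
$$
H(z,t_0)=\lim_{T\to\infty}\int_0^Te^{\lambda t}\,\Gamma(\omega_t(z),t_0+t)\,dt .
$$
The right-hand side belongs to $\CC$ by i) and ii). $\square$

\medskip
\textbf{Proof of Theorem~\ref{th:main}.} Let $\varphi\in S$. For
$k=1,\ldots,p$ let $f_k$ be the unique linear combination of
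$\varphi,\varphi^2,\ldots,\varphi^p$ such that $f_k=z^k+O(z^{p+1})$. If
$f=P\circ\varphi$ and $\deg P\le p$, then
\begin{equation}\label{eq:basis}
f=b_0+b_1f_1+\cdots+b_pf_p .
\end{equation}
An asterisk will mark the value taken by a series depending on $\varphi$ and
$\kappa$ when $\varphi=K$ and $\kappa=1$. By (\ref{eq:koebe}),
$(-1)^{p-k}(f_k^*-z^k)=\sum_{n>p}D(p,k,n)z^n$. So inequality (\ref{eq:main})
will follow once we prove that
\begin{equation}\label{eq:goal}
(-1)^{p-k}(f_k-z^k)\ll(-1)^{p-k}(f_k^*-z^k),\qquad k=1,\ldots,p .
\end{equation}

We begin by splitting the left-hand side into two parts. Put $U=\varphi/z$ and
$V=U-1=a_2z+a_3z^2+\cdots$. By Lemma~\ref{lm:known}\,b), $U\ll U^*$ and
$V\ll V^*$. Let
$$
e_j(u)=\binom pj u^j(1-u)^{p-j},\qquad G_k(u)=\sum_{j=k}^pe_j(u),\qquad
g_k=z^kG_k(U),
$$
with $G_{p+1}=g_{p+1}=0$. For $1\le k\le p$ we have $G_k(1)=1$, and the sum
for $G_k'$ telescopes:
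\begin{equation}\label{eq:G}
uG_k'(u)=ke_k(u)=k\big(G_k(u)-G_{k+1}(u)\big).
\end{equation}
Integrating $G_k'$ from $1$ to $U$, we find
\begin{equation}\label{eq:Z}
Z_k:=(-1)^{p-k}(g_k-z^k)
=k\binom pk z^k\sum_{i=0}^{k-1}\binom{k-1}{i}\frac{V^{p-k+1+i}}{p-k+1+i}.
\end{equation}
Hence $Z_k\ll Z_k^*$ and $g_k=z^k+O(z^{p+1})$. Define
$$
Y_k=(-1)^{p-k}\,\frac{f_k-g_k}{\varphi}.
$$
Then $Y_k=O(z^p)$, each coefficient of $Y_k$ is a polynomial in finitely many
of the $a_j$, and
\begin{equation}\label{eq:split}
(-1)^{p-k}(f_k-z^k)=\varphi Y_k+Z_k .
\end{equation}
By Lemma~\ref{lm:prop}\,b), relation (\ref{eq:goal}) is a consequence of
\begin{equation}\label{eq:Y}
Y_k\lhd Y_k^*,\qquad k=1,\ldots,p .
\end{equation}

Since $\CC$ is closed, it is enough to prove (\ref{eq:Y}) for the functions
$\varphi$ in Lemma~\ref{lm:known}\,a). We replace $\varphi$ by $\varphi_t$ in
all the above definitions and compute $LY_k$. For a scalar function $c(t)$ we
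have $L(c\varphi_t^j)=(jc-\dot c)\varphi_t^j$. So $Lf_k$ is a linear
combination of $\varphi_t,\ldots,\varphi_t^p$. It differs by $O(z^{p+1})$ from
$$
Lz^k=kz^k\,\frac{1-\kappa z}{1+\kappa z}
=kz^k+2k\sum_{j>k}(-\kappa)^{j-k}z^j ,
$$
and (\ref{eq:basis}) gives
\begin{equation}\label{eq:Lf}
Lf_k=kf_k+2k\sum_{j=k+1}^p(-\kappa)^{j-k}f_j .
\end{equation}
Next, $Lz^k=kz^k\big(1-\frac{2\kappa z}{1+\kappa z}\big)$ and
$LU=\frac{2\kappa z}{1+\kappa z}\,U$. Together with (\ref{eq:G}) this yields
$$
Lg_k=kg_k+\frac{2\kappa z^{k+1}}{1+\kappa z}\big(UG_k'(U)-kG_k(U)\big)
=kg_k-\frac{2k\kappa\,g_{k+1}}{1+\kappa z}.
$$
Since $zg_j-g_{j+1}=z^{j+1}e_j(U)$, we also have
$$
(1+\kappa z)\sum_{j=k+1}^p(-\kappa)^{j-k}g_j
=-\kappa g_{k+1}-\sum_{j=k+1}^p(-\kappa)^{j-k+1}z^{j+1}e_j(U).
$$
Therefore
\begin{equation}\label{eq:Lg}
Lg_k=kg_k+2k\sum_{j=k+1}^p(-\kappa)^{j-k}g_j
+\frac{2k}{1+\kappa z}\sum_{j=k+1}^p(-\kappa)^{j-k+1}z^{j+1}e_j(U).
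\end{equation}
Subtract (\ref{eq:Lg}) from (\ref{eq:Lf}) and multiply by
$(-1)^{p-k}/\varphi_t$. Using $L(h/\varphi_t)=(Lh-h)/\varphi_t$,
$\varphi_t=zU$ and $e_j(U)=(-1)^{p-j}\binom pjU^jV^{p-j}$, we obtain
\begin{equation}\label{eq:LY}
LY_k=(k-1)Y_k+2k\sum_{j=k+1}^p\kappa^{j-k}Y_j+\frac{2W_k}{1+\kappa z},
\end{equation}
where
$$
W_k=k\sum_{j=k+1}^p\binom pj\kappa^{j-k+1}z^jU^{j-1}V^{p-j}.
$$
All the minus signs have disappeared. In particular $W_k\ll W_k^*$. Moreover,
$W_k=O(z^p)$, and $\{W_k^*\}_p=k\sum_{j=k+1}^p\binom pj2^{p-j}>0$ for $k<p$.
Applied to $\varphi_t\equiv K$, $\kappa\equiv1$, the same computation shows
that the starred series satisfy (\ref{eq:LY}) with $\kappa=1$.

We now prove (\ref{eq:Y}) for all $t\ge0$ by downward induction on $k$. For
$k=p$ we have $f_p=g_p=\varphi_t^p$, so $Y_p=Y_p^*=0$. Let $k<p$ and suppose
that $Y_j\lhd Y_j^*$ for all $j>k$ and all $t$. By Lemma~\ref{lm:prop}\,a),
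$$
r:=2k\sum_{j=k+1}^p\kappa^{j-k}Y_j\ \lhd\ r^*:=2k\sum_{j=k+1}^pY_j^* .
$$
The coefficients of $Y_k$ are polynomials in those of $\varphi_t$, so they are
bounded and continuously differentiable in $t$. Lemma~\ref{lm:comp} with
$h=Y_k$, $q=W_k$, $N=p$ and $\lambda=k-1$ gives $Y_k\lhd Y_k^*$. This proves
(\ref{eq:Y}), (\ref{eq:goal}) and (\ref{eq:main}).

Suppose finally that equality holds in (\ref{eq:main}) for some $n>p$. As $f$
is not constant, $b_k\ne0$ for some $k\in\{1,\ldots,p\}$, and then
$|\{f_k\}_n|=D(p,k,n)$. Every term in (\ref{eq:split}) and (\ref{eq:Z}) is
majorized by its starred counterpart. Hence
$$
|\{z^kV^{p-k+1}\}_n|=\{z^k(V^*)^{p-k+1}\}_n .
$$
The coefficient on the left is a sum of products of the $a_j$, one of which is
$a_2^{p-k}a_{n-p+1}$. It follows that $|a_{n-p+1}|=n-p+1$, and
$\varphi(z)=\overline\varepsilon K(\varepsilon z)$ by
Lemma~\ref{lm:known}\,b). Thus $f$ is a polynomial of degree at most $p$ in
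$K(\varepsilon z)$. For every such $f$, formula (\ref{eq:koebe}) applied to
$f(\overline\varepsilon z)$ gives
$$
|b_n|=\Big|\sum_{k=1}^pD(p,k,n)(-\overline\varepsilon)^kb_k\Big| .
$$
So equality holds in (\ref{eq:main}) exactly when the numbers
$(-\overline\varepsilon)^kb_k$ lie on one ray. $\square$

\medskip
\textbf{Remark~1}. The idea of following a weighted sum of squared coefficients
along a L\"owner chain, with Lemma~\ref{lm:known}\,c) controlling the sign of
its derivative, is due to de Branges \cite{deBranges}, who also applied it to
powers of univalent functions \cite{deBrangesPowers}. The use of the
substitution $z\mapsto\omega_t(z)$ follows Weinstein \cite{Weinstein}. For
$h=\log(\varphi_t/z)$, $N=1$, $\lambda=0$, $r=0$ and $q=\kappa z$,
Lemma~\ref{lm:comp} reduces to de Branges' inequality for the logarithmic
coefficients. What we add is the treatment of general terms $r$ and $q$, which
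allows the lemma to be iterated, and the decomposition (\ref{eq:split}).

\textbf{Remark~2}. For $p\ge2$ Goodman's conjecture for arbitrary $p$-valent
functions remains open. Our proof uses the L\"owner chain $e^t\varphi_t$, that
is, an exhaustion of the finite part of $\R(P)$ by simply connected domains.
This is not available on a $p$-sheeted surface of positive genus or with
several points over infinity. Corollary~\ref{cr:rat} below treats the simplest
case of the second kind.

\section{Corollaries}

We start with the inequalities in the class $S$ that are equivalent to
Theorem~\ref{th:main} (cf.\ \cite{LS}).

\begin{corollary}\label{cr:LS}
Let $\varphi\in S$ and let $\psi$ be its inverse near the origin. Then for
$1\le k\le p<n$
$$
\Big|\sum_{j=k}^p\{\psi^k\}_j\,\{\varphi^j\}_n\Big|\le D(p,k,n).
$$
Equality holds precisely for the rotations of the Koebe function.
\end{corollary}

\textbf{Proof.} The function $\sum_{j=k}^p\{\psi^k\}_j\varphi^j$ belongs to
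$\M_p$ and equals $z^k+O(z^{p+1})$, so it is $f_k$. The inequality is
(\ref{eq:goal}), and the equality case was found at the end of the proof of
Theorem~\ref{th:main}. $\square$

For $k=p=1$ this is de Branges' theorem. For $k=1$, $n=p+1$ it is L\"owner's
estimate \cite{Loewner} $|\{\psi\}_n|\le(2n)!/(n!\,(n+1)!)$. For $k=1$, $p=2$
it reads
$$
\Big|a_n-a_2\sum_{j=1}^{n-1}a_ja_{n-j}\Big|\le\frac{n(n^2-4)}3,
\qquad n\ge3\quad(a_1=1).
$$

\begin{corollary}\label{cr:dist}
Let $f=\sum b_nz^n\in\M_p$ and $\Phi_k(z)=\sum_{n>p}D(p,k,n)z^n$. Then for all
$z\in\D$ and $m\ge0$
$$
\Big|\frac{d^m}{dz^m}\Big(f(z)-\sum_{k=0}^pb_kz^k\Big)\Big|
\le\sum_{k=1}^p|b_k|\,\Phi_k^{(m)}(|z|),
$$
and
$$
\limsup_{r\to1}\,(1-r)^{2p}\max_{|z|=r}|f(z)|
\le\frac1p\sum_{k=1}^pk\binom{2p}{p-k}|b_k| .
$$
Both estimates are sharp for any prescribed $|b_1|,\ldots,|b_p|$.
\end{corollary}

\textbf{Proof.} The first estimate follows from (\ref{eq:main}) by termwise
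differentiation. The second follows from the first with $m=0$, because
$$
D(p,k,n)\sim\frac{2k\,n^{2p-1}}{(p+k)!\,(p-k)!}\quad(n\to\infty),\qquad
\sum_{n\ge1}n^{2p-1}r^n\sim\frac{(2p-1)!}{(1-r)^{2p}}\quad(r\to1).
$$
By (\ref{eq:koebe}), both become equalities (the first one for $0\le z<1$) when
$f=P\circ K$ and $(-1)^{p-k}b_k\ge0$ for $k=1,\ldots,p$. $\square$

A holomorphic function $g$ in $\D$ is called $p$-valently starlike if it has
exactly $p$ zeros and $\re(zg'/g)>0$ in some annulus $\rho<|z|<1$ free of
zeros. A holomorphic function $f$ in $\D$ is called $p$-valently
close-to-convex if $\re(zf'/g)>0$ in such an annulus for some $p$-valently
starlike $g$ (cf.\ \cite{Liv65}; we need no normalization at the origin).
Taking $g=f$ shows that starlike functions are close-to-convex.

\begin{corollary}\label{cr:ctc}
Goodman's inequality \emph{(\ref{eq:main})} holds for all $n>p$ for every
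$p$-valently close-to-convex function, and in particular for every $p$-valently
starlike function.
\end{corollary}

\textbf{Proof.} It is known that such functions are polynomials of univalent
functions (see Lyzzaik \cite{Lyzzaik}); we include a short argument sufficient
for our purpose. Fix $r\in(\rho,1)$. Define $F:\C\to\C$ by $F=f$ in $|z|\le r$
and
$$
F(e^t\zeta)=f(\zeta)+(e^t-1)g(\zeta),\qquad \zeta=re^{i\theta},\quad t\ge0 .
$$
This function is locally Lipschitz. The quotient
$$
\tau=\frac{\partial F/\partial\theta}{i\,\partial F/\partial t}
=e^{-t}\,\frac{\zeta f'(\zeta)}{g(\zeta)}
+(1-e^{-t})\,\frac{\zeta g'(\zeta)}{g(\zeta)}
$$
stays in a compact subset of the right half-plane. So the complex dilatation of
$F$ vanishes for $|z|<r$ and has modulus $|1-\tau|/|1+\tau|\le c<1$ for
$|z|>r$. By the measurable Riemann mapping theorem and the Sto\"{\i}low
factorization \cite[Chapter~5]{AIM}, $F=P\circ\chi$, where $P$ is entire and
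$\chi$ is a quasiconformal homeomorphism of $\C$ with the same dilatation as
$F$. In particular $\chi$ is conformal in $|z|<r$. As $t\to\infty$, we have
$F(e^t\zeta)=e^t(g(\zeta)+o(1))$. Thus $F$ tends to infinity and has winding
number $p$ on large circles, and $P$ is a polynomial of degree $p$. Hence
$f(rz)\in\M_p$. Apply Theorem~\ref{th:main} and let $r\to1$. $\square$

\begin{corollary}\label{cr:rat}
Let $\varphi\in S$, let $R$ be a rational function of degree two, and suppose
that $f=R\circ\varphi$ has no poles in $\D$. Then \emph{(\ref{eq:main})} holds
with $p=2$ for all $n>2$.
\end{corollary}

\textbf{Proof.} The poles $w_1,w_2\in\overline\C$ of $R$, listed with
multiplicity, are omitted by $\varphi$. So the functions
$\chi_i=\varphi/(1-\varphi/w_i)$, $i=1,2$, belong to $S$, and $f-b_0$ is a
linear combination of $\chi_1$ and $\chi_1\chi_2$. Comparing the first two
coefficients, we get
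$$
f=b_0+b_1(\chi_1-a\chi_1\chi_2)+b_2\chi_1\chi_2,\qquad a=\{\chi_1\}_2 .
$$
Here $\chi_1\chi_2\ll K^2$ and $\{K^2\}_n=D(2,2,n)$. Put $V_i=\chi_i/z-1$. For
$p=2$ the series $Y_1$ constructed from $\chi_1$ is $a\chi_1-V_1$, and
$Y_1^*=2K-V^*$. By (\ref{eq:Y}) and Lemma~\ref{lm:prop}\,b), the latter applied
with $\chi_2$,
$$
a\chi_1\chi_2-\chi_1+z=\chi_2Y_1+zV_1V_2\ll KY_1^*+z(V^*)^2=2K^2-K+z .
$$
The last series equals $\sum_{n>2}D(2,1,n)z^n$. $\square$

This corollary covers functions outside $\M_2$. For example, if
$R(w)=w+iw/(1+4w)$, then $R\circ K$ has two critical points in $\D$, whereas a
function in $\M_2$ has at most one.

Our last corollary is a family of lower bounds for the largest modulus of a
critical value of a polynomial. As in \cite[Corollary~4]{Dubinin}, the
constants are determined by the shifted Chebyshev polynomials, here in the
limit of large degree.

\begin{corollary}\label{cr:crit}
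Let $Q$ be a polynomial of degree $d\ge2$ with $Q(0)=0$, and let
$M=\max\{|Q(z)|:Q'(z)=0\}$. Let $P$ be a polynomial of degree at most $p$, and
write
$$
P(1/z)=\sum_{n\ge0}\gamma_n\,Q(z)^{-n/d}
$$
near infinity, with a fixed branch of $Q^{1/d}$. Then
$$
|\gamma_n|\le\sum_{k=1}^pD(p,k,n)\,M^{(n-k)/d}\,|\gamma_k|,\qquad n>p .
$$
None of the constants $D(p,k,n)$ can be replaced by a smaller one independent
of $d$.
\end{corollary}

\textbf{Proof.} We may assume that $P$ is not constant. Let $\rho>M$. The set
$\Omega=\{z:|Q(z)|>\rho\}$ is connected by the maximum principle, and $Q$ is an
unbranched $d$-fold covering of $\{|w|>\rho\}$ by $\Omega$. Hence
$\zeta=Q(z)^{-1/d}$ maps $\Omega\cup\{\infty\}$ conformally onto the disk
$|\zeta|<\rho^{-1/d}$. Since $0\notin\Omega$, the function $1/z(\zeta)$ is
holomorphic and univalent in this disk. Thus
$\sum\gamma_n\rho^{-n/d}\zeta^n\in\M_p$. Apply Theorem~\ref{th:main} and let
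$\rho\to M$.

Now take $Q(z)=T_d(z+\cos(\pi/(2d)))$, where $T_d$ is the Chebyshev polynomial
of the first kind. Then $Q(0)=0$ and $M=1$. Setting
$z+\cos(\pi/(2d))=(\xi+1/\xi)/2$ with $\xi$ near $0$, we have
$$
\zeta=2^{1/d}\,\xi\,(1+\xi^{2d})^{-1/d},\qquad
\frac1z=\frac{2\xi}{1-2\xi\cos(\pi/(2d))+\xi^2}.
$$
So $1/z(\zeta)\to2K(\zeta)$ coefficientwise as $d\to\infty$. Choose $P$ with
$P(2K)=f_k^*$. Then $\gamma_k\to1$, $\gamma_j\to0$ for the other $j\le p$, and
$|\gamma_n|\to D(p,k,n)$. $\square$

\begin{thebibliography}{99}

\bibitem{DubininUMN} V.N.\,Dubinin, \emph{Methods of geometric function theory
in classical and modern problems for polynomials}, Russian Math. Surveys,
67(4)(2012), pp.599--684.

\bibitem{Dubinin} V.N.\,Dubinin, \emph{Four-point distortion theorem for
complex polynomials}, arXiv:1301.3985 (2013).

\bibitem{Goodman48} A.W.\,Goodman, \emph{On some determinants related to
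$p$-valent functions}, Trans. Amer. Math. Soc., 63(1948), pp.175--192.

\bibitem{Goodman68} A.W.\,Goodman, \emph{Open problems on univalent and
multivalent functions}, Bull. Amer. Math. Soc., 74(1968), pp.1035--1050.

\bibitem{deBranges} L.\,de Branges, \emph{A proof of the Bieberbach
conjecture}, Acta Math., 154(1985), pp.137--152.

\bibitem{GR} A.W.\,Goodman, M.S.\,Robertson, \emph{A class of multivalent
functions}, Trans. Amer. Math. Soc., 70(1951), pp.127--136.

\bibitem{Liv65} A.E.\,Livingston, \emph{$p$-valent close-to-convex functions},
Trans. Amer. Math. Soc., 115(1965), pp.161--179.

\bibitem{Liv69} A.E.\,Livingston, \emph{The coefficients of multivalent
close-to-convex functions}, Proc. Amer. Math. Soc., 21(1969), pp.545--552.

\bibitem{Leach} R.J.\,Leach, \emph{Coefficient estimates for certain
multivalent functions}, Pacific J. Math., 74(1978), pp.133--142.

\bibitem{LS} A.\,Lyzzaik, D.\,Styer, \emph{Goodman's conjecture and the
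coefficients of univalent functions}, Proc. Amer. Math. Soc., 69(1978),
pp.111--114.

\bibitem{Todorov} P.G.\,Todorov, \emph{On the coefficients of $p$-valent
functions which are polynomials of univalent functions}, Proc. Amer. Math.
Soc., 97(1986), pp.605--608.

\bibitem{Grinshpan} A.Z.\,Grinshpan, \emph{On the Goodman conjecture and
related functions of several complex variables}, St. Petersburg Math. J.,
9(3)(1998), pp.595--600.

\bibitem{Loewner} K.\,L\"owner, \emph{Untersuchungen \"uber schlichte konforme
Abbildungen des Einheitskreises.~I}, Math. Ann., 89(1923), pp.103--121.

\bibitem{Duren} P.L.\,Duren, \emph{Univalent functions}, Grundlehren Math.
Wiss., 259, Springer-Verlag, New York, 1983.

\bibitem{AG} R.\,Askey, G.\,Gasper, \emph{Positive Jacobi polynomial sums.~II},
Amer. J. Math., 98(1976), pp.709--737.

\bibitem{Weinstein} L.\,Weinstein, \emph{The Bieberbach conjecture}, Internat.
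Math. Res. Notices, 1991, no.5, pp.61--64.

\bibitem{KS} W.\,Koepf, D.\,Schmersau, \emph{On the de Branges theorem},
arXiv:math/9603216 (1996).

\bibitem{deBrangesPowers} L.\,de Branges, \emph{Powers of Riemann mapping
functions}, in: The Bieberbach conjecture, Math. Surveys Monogr., 21, Amer.
Math. Soc., Providence, R.I., 1986.

\bibitem{Lyzzaik} A.\,Lyzzaik, \emph{Multivalent linearly accessible functions
and close-to-convex functions}, Proc. London Math. Soc. (3), 44(1982),
pp.178--192.

\bibitem{AIM} K.\,Astala, T.\,Iwaniec, G.\,Martin, \emph{Elliptic partial
differential equations and quasiconformal mappings in the plane}, Princeton
Univ. Press, Princeton, 2009.

\end{thebibliography}
\end{document}
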